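\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Uniqueness and stability for superadditive dispersion]{\bf Uniqueness and stability of periodic and solitary waves in Korteweg--de Vries equations with superadditive dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Stability of travelling waves in equations of Korteweg--de Vries type, and convergence of Petviashvili's method near them, depend on spectral and slope conditions that are usually verified by explicit formulas, by scaling, or by a maximum principle. We prove these conditions for the quadratic nonlinearity and every superadditive dispersion symbol, in particular every convex increasing one, at all amplitudes, both on the circle and on the line. The ground states form a single analytic curve. Each of them is non-degenerate, is the only energy minimizer with its momentum up to translation, is orbitally stable, and attracts Petviashvili's iterations. The results cover periodic waves of the fractional Korteweg--de Vries equation of every order $\alpha>2$ and non-homogeneous symbols of arbitrary growth. They follow from a sharp inequality for the linearized operator, for which the Benjamin--Ono equation is the extremal case.
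\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A standard class of models for long nonlinear waves is
\begin{equation}
\label{kdv}
u_t+2uu_x-(\cA u)_x=0, \qquad \widehat{\cA u}(\xi)=a(\xi)\hat u(\xi),
\end{equation}
where the symbol $a$ is determined by the linear dispersion relation. The choice $a(\xi)=|\xi|^\alpha$ gives the fractional Korteweg--de Vries (KdV) equation, which includes the KdV equation ($\alpha=2$) and the Benjamin--Ono (BO) equation ($\alpha=1$).

Since the works \cite{ABH,BSS,W}, stability of a travelling wave of \eqref{kdv} has been reduced to three conditions: the linearized operator has one negative eigenvalue, its kernel is generated by translations, and the momentum increases with the speed. The first two conditions also enter the convergence theory \cite{PelSt} of Petviashvili's method \cite{Pet}, by which the waves are commonly computed. The difficulty is to verify the conditions for a wave that is not known explicitly.

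Albert \cite{A92} derived the first two conditions from log-concavity of the Fourier transform of the wave, and Angulo and Natali \cite{AN} adapted this criterion to periodic waves. In both papers the criterion is checked on explicit solutions; see \cite{AL} for recent work based on total positivity. Uniqueness is classical for the BO equation \cite{AT}. Frank and Lenzmann \cite{FL} proved uniqueness and non-degeneracy of solitary ground states for $\alpha<2$, where the third condition is decided by scaling. Uniqueness and non-degeneracy were recently obtained for the sum of the Laplacian and a lower-order fractional Laplacian \cite{SZZ}. These proofs rest on maximum principles, which are lost for operators of order greater than two. For the Kawahara and Benjamin equations, uniqueness and stability were proved near explicitly solvable cases in \cite{KM,ADM}. For more general symbols, concentration compactness gives stability of the set of energy minimizers \cite{A99}, but it does not show that this set is one orbit or that every speed occurs.

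Periodic waves have no scaling symmetry even if the symbol is homogeneous. For the fractional KdV equation with $\alpha\le2$ they were studied variationally in \cite{HJ,HS,NLP}; in \cite{NLP}, non-degeneracy is conjectured and the slope of the momentum is computed numerically. Le and Pelinovsky \cite{LP} analyzed Petviashvili's method near these waves. They also assume $\alpha\le2$, and they point out that for $\alpha>2$ the profile may oscillate, so that the available methods do not apply.

The purpose of this work is to prove all three conditions, together with uniqueness, from one inequality for the symbol. We treat the circle $\Omega=\T=\R/2\pi\Z$ and the line $\Omega=\R$ at the same time. The set of frequencies is $\Lambda=\Z$ or $\Lambda=\R$ respectively, and $\Lambda_+:=\Lambda\cap[0,\infty)$. Throughout the paper, $a:\Lambda\to\R$ is even and continuous, and
\begin{equation}
\label{A}
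a(0)=0,\qquad a(\xi)>0\ \ (\xi\ne0),\qquad a(\xi+\eta)\ge a(\xi)+a(\eta)\ \ (\xi,\eta\in\Lambda_+).
\end{equation}
The last condition, superadditivity, holds if $a$ is convex or, more generally, if $a(\xi)/\xi$ is nondecreasing for $\xi>0$. No smoothness, homogeneity, or upper bound is required.

We use the normalization
$$
\hat u(\xi)=\frac1{2\pi}\int_\Omega ue^{-i\xi x}dx,\qquad
\langle u,v\rangle=\frac1{2\pi}\int_\Omega uv\,dx=\int_\Lambda\hat u\,\overline{\hat v}\,d\xi,\qquad \|u\|^2=\langle u,u\rangle,
$$
where integrals over $\Z$ are sums and all functions of $x$ are real. Then $\widehat{uv}=\hat u*\hat v$. The energy space $X$ consists of all $u\in L^2(\Omega)$ with $\int_\Lambda a|\hat u|^2d\xi<\infty$. The energy and the momentum of \eqref{kdv} are
$$
E(u)=\frac12\langle\cA u,u\rangle-\frac13\langle u^2,u\rangle,\qquad F(u)=\frac12\|u\|^2 .
$$
We look for waves $u=\psi(x-ct)$ with $c>0$ that satisfy
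\begin{equation}
\label{ode}
\cL_c\psi=\psi^2,\qquad \cL_c:=c+\cA,\qquad \psi\in X.
\end{equation}
On the circle, the constant of integration has been removed by a Galilean transformation. The linearized operator is
$$
\cH_c:=\cL_c-2\psi .
$$

One cannot expect uniqueness among all solutions of \eqref{ode}, since there are infinitely many multi-pulse solutions for some convex quartic symbols \cite{BCT}. Let $\cC$ be the closed cone of functions $u\in L^2(\Omega)$ such that $\hat u$ is even, nonnegative, and nonincreasing on $\Lambda_+$. A non-constant solution of \eqref{ode} in $\cC$ will be called a {\em principal wave}. Theorem \ref{theorem-2} shows that the principal waves are exactly the ground states, up to the symmetries of the equation. We set
$$
c_*:=a(1)\quad\text{if }\Omega=\T,\qquad c_*:=0\quad\text{if }\Omega=\R .
$$
Section \ref{sec-2} establishes the properties of $\hat\psi$ on which all proofs are based. The following theorem is proved in Section \ref{sec-3}.

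\begin{theorem}
\label{theorem-1}
Assume \eqref{A}. For every $c>c_*$ there is exactly one principal wave $\psi_c$, and there is none for $0<c\le c_*$. The map $c\mapsto\psi_c\in X$ is real analytic, and
\begin{equation}
\label{main-ineq}
\langle\cH_cv,v\rangle\ge-2c\,\frac{\langle v,\psi_c\rangle^2}{\|\psi_c\|^2}\qquad\text{for every } v\in X.
\end{equation}
The operator $\cH_c$ has exactly one negative eigenvalue, which is simple, and $\ker\cH_c={\rm span}\{\psi_c'\}$. The rest of its spectrum is positive and separated from zero. Moreover,
\begin{equation}
\label{slope}
\frac{d}{dc}\|\psi_c\|^2\ge\frac1c\|\psi_c\|^2>0 .
\end{equation}
\end{theorem}

\begin{remark}
Assumption \eqref{A} holds for $|\xi|^\alpha$ with any $\alpha\ge1$, for the intermediate long wave symbol $\xi\coth(h\xi)-1/h$, for Smith's symbol $\sqrt{1+\xi^2}-1$, and for all combinations of these with positive coefficients. In particular, it holds for the Kawahara symbol $\xi^4+\beta\xi^2$ with $\beta\ge0$. The profile $\psi_c$ need not be positive or have a single lobe. If $a$ satisfies \eqref{A} on $\R$, then so does $a(k\,\cdot)$ for every $k>0$, so all periods are covered.
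\end{remark}

\begin{remark}
\label{remark-sharp}
Both inequalities are sharp. For the BO equation, \eqref{slope} is an equality, and so is \eqref{main-ineq} for $v=\partial_c\psi_c$. For solitary waves with $a=|\xi|^\alpha$, scaling gives $\|\psi_c\|^2=Cc^{2-1/\alpha}$, so \eqref{slope} fails as soon as $\alpha<1$.
\end{remark}

To state the variational results, let $\bar u$ denote the mean value $\hat u(0)$ if $\Omega=\T$, and put $\bar u:=0$ if $\Omega=\R$. Define
$$
X_0:=\{u\in X:\ \bar u=0\},\qquad \phi_c:=\psi_c-\bar\psi_c,\qquad \omega_c:=c-2\bar\psi_c .
$$
Thus $\phi_c$ is the Galilean image of $\psi_c$ in $X_0$, and $\omega_c$ is its speed. For fixed $c$ we equip $X$ with the inner product $(u,v)_X:=\langle\cL_cu,v\rangle$ and write
$$
d_c(u):=\inf_{b\in\R}\|u-\psi_c(\cdot-b)\|_X .
$$
The next theorem is proved in Section \ref{sec-4}.

\begin{theorem}
\label{theorem-2}
Assume \eqref{A}.
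\begin{itemize}
\item[(a)] For every $c>c_*$ the wave $\psi_c$ is orbitally stable. Namely, there are $\epsilon,C>0$ such that if $I\ni0$ is an interval, $u\in C(I,X)$ is a solution of \eqref{kdv} that conserves $E$ and $F$, and $d_c(u(0))\le\epsilon$, then $d_c(u(t))\le C\,d_c(u(0))$ for all $t\in I$.
\item[(b)] The function $c\mapsto F(\phi_c)$ has positive derivative and maps $(c_*,\infty)$ onto $(0,\infty)$. The minimizers of $E$ on $\{u\in X_0: F(u)=F(\phi_c)\}$ are exactly the translates of $\phi_c$.
\item[(c)] The function $c\mapsto\omega_c$ is a bijection of $(c_*,\infty)$ onto $(-c_*,\infty)$. The minimizers of
$$
J(u):=\frac{\langle(\omega_c+\cA)u,u\rangle^3}{\langle u^2,u\rangle^2},\qquad u\in X_0,\quad\langle u^2,u\rangle>0,
$$
are exactly the positive multiples of the translates of $\phi_c$.
\end{itemize}
\end{theorem}

\begin{remark}
On the circle, adding a constant to $a(n)$ for $n\ne0$ only changes the frame of reference in \eqref{kdv}. If the sequence $\{a(n)\}_{n\ge1}$ is convex and $a(2)>a(1)$, then adding $a(2)-2a(1)$ produces a symbol that satisfies \eqref{A}. Hence the theorems also apply to the Benjamin symbol $n^2-\gamma|n|$ with $\gamma<3$, to the Kawahara symbol $n^4-\gamma n^2$ with $\gamma<5$, and to the Ostrovsky symbol $n^2+\gamma n^{-2}$ with $0\le\gamma<4$. In each case the range extends up to the resonance $a(1)=a(2)$ of the first two harmonics.
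\end{remark}

\begin{remark}
Part (a) applies to each solution for as long as it exists; the Cauchy problem is not studied here. On the circle the perturbations have the period of the wave, and nothing is claimed about perturbations with longer periods.
\end{remark}

Petviashvili's method for \eqref{ode}, which is the shifted method of \cite{LP}, is the iteration
\begin{equation}
\label{T}
w_{n+1}=T_c(w_n):=\left[\frac{\langle\cL_cw_n,w_n\rangle}{\langle w_n^2,w_n\rangle}\right]^2\cL_c^{-1}(w_n^2).
\end{equation}
The convergence proof in \cite{LP} uses $\psi(x)>0$ to exclude eigenvalues of the linearized iteration below $-1$. The last theorem, proved in Section \ref{sec-5}, does not need this property.

\begin{theorem}
\label{theorem-3}
Assume \eqref{A}. For every $c>c_*$ there are $\epsilon,C>0$ and $r\in(0,1)$ with the following property. If $w_0\in X$ and $d_c(w_0)\le\epsilon$, then the iterations \eqref{T} are well defined and there is $b\in\R$ such that
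$$
\|w_n-\psi_c(\cdot-b)\|_X\le Cr^nd_c(w_0),\qquad n\ge0 .
$$
\end{theorem}

\begin{remark}
The main new step is the inequality
$$
\hat\psi(0)\,\hat\psi(\xi+\eta)\le\hat\psi(\xi)\,\hat\psi(\eta),\qquad \xi,\eta\in\Lambda_+ .
$$
It is weaker than the log-concavity assumed in \cite{A92,AN}, it can be deduced from \eqref{A} without knowing $\psi$, and it gives the slope condition as well as the spectral conditions. The idea of studying $\cH_c$ through positivity in Fourier space is taken from \cite{A92}. Periodic waves with positive Fourier coefficients were constructed in \cite{C}. The passage from non-degeneracy to uniqueness by deformation of the symbol follows the strategy of \cite{FL}, and rearrangement in Fourier space is used as in \cite{LS}.
\end{remark}

\section{Fourier transform of the principal waves}
\label{sec-2}

Section \ref{sec-21} contains elementary facts, Section \ref{sec-22} the key inequality and the resulting bounds, and Section \ref{sec-23} the case of the BO equation. We write $f:=\hat\psi$ and $m:=c+a$, so that \eqref{ode} reads
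\begin{equation}
\label{fourier}
mf=f*f .
\end{equation}

\subsection{Regularity and monotonicity}
\label{sec-21}

By \eqref{A}, the symbol $a$ is strictly increasing on $\Lambda_+$ and
\begin{equation}
\label{growth}
m(\xi)\ge c+a(1)\lfloor|\xi|\rfloor\ge\kappa(1+|\xi|),
\end{equation}
where $\kappa>0$ depends only on $c$ and $a(1)$. Hence $X\subset H^{1/2}\subset L^q$ for $2\le q<\infty$, and $1/m\in L^2(\Lambda)$. Since $|\hat u*\hat v|\le\|u\|\|v\|$, we have
\begin{equation}
\label{bilinear}
\|\cL_c^{-1}(uv)\|\le\|1/m\|_{L^2(\Lambda)}\|u\|\|v\| .
\end{equation}
The convolution of the indicator functions of two centered intervals in $\Lambda$ is even and nonincreasing on $\Lambda_+$. By superposition, and since $1/m$ is decreasing on $\Lambda_+$,
\begin{equation}
\label{cone}
u\in\cC\quad\Longrightarrow\quad\cL_c^{-1}(u^2)\in\cC .
\end{equation}

\begin{lemma}
\label{lemma-basic}
Let $\psi\in\cC$ be non-constant and satisfy \eqref{fourier}. Then $\psi$ and $\cA\psi$ belong to $H^k(\Omega)$ for every $k$, so $\psi$ is a principal wave. The function $f$ is continuous, positive, and strictly decreasing on $\Lambda_+$, and
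\begin{equation}
\label{mass}
\|\psi\|^2=cf(0),\qquad f(\xi)\le\frac{cf(0)}{m(\xi)} .
\end{equation}
\end{lemma}

\begin{proof}
The function $f*f$ is continuous and is bounded by its value $\|\psi\|^2$ at the origin. This gives the continuity of $f$ and \eqref{mass}. By \eqref{growth}, $f\in L^{4/3}(\Lambda)$, so that $\psi^2\in L^2$ and $\psi\in H^1$. If $\psi\in H^k$ with $k\ge1$, then $\cL_c\psi=\psi^2\in H^k$ and $\psi\in H^{k+1}$. This proves the regularity.

Since $\psi$ is not constant, $f$ is positive on $[-s,s]\cap\Lambda$ for some positive $s\in\Lambda$. Each application of \eqref{fourier} doubles the length of the interval of positivity, so $f>0$ on $\Lambda$. Finally, $f$ is the product of the positive nonincreasing function $f*f$ and the strictly decreasing function $1/m$ on $\Lambda_+$.
\end{proof}

\subsection{Submultiplicativity}
\label{sec-22}

\begin{lemma}
\label{lemma-key}
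Every principal wave satisfies
\begin{equation}
\label{key}
f(\xi+\eta)\le\frac{f(\xi)f(\eta)}{f(0)}\le f(\xi-\eta),\qquad\xi,\eta\in\Lambda_+ .
\end{equation}
The second inequality is strict if $\xi,\eta>0$. If $a(\xi)=a(1)|\xi|$, the first inequality is an identity.
\end{lemma}

\begin{proof}
For $\xi\ge\eta\ge0$ we have $f(\xi)f(\eta)/f(0)\le f(\xi)\le f(\xi-\eta)$, with strict inequalities if $\eta>0$. This proves the statements about the second inequality.

Let $\int_+$ denote the integral over $\Lambda_+$, where the point $0$ is given the weight $1/2$ if $\Lambda=\Z$. In both cases $\int_\Lambda g=\int_+[g(\zeta)+g(-\zeta)]\,d\zeta$. We identify a function on $\Lambda_+\times\Lambda_+$ with the integral operator that has this kernel, and products of capital letters denote compositions. Introduce the symmetric kernels
$$
P(\xi,\eta):=f(\xi-\eta),\qquad H(\xi,\eta):=f(\xi+\eta),\qquad R(\xi,\eta):=\frac{f(\xi)f(\eta)}{f(0)},
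$$
and put $B:=P-R$ and $D:=R-H$. We know that $B\ge0$ pointwise, and we have to show that $D\ge0$ pointwise.

{\em Step 1: an equation for $D$.} By \eqref{fourier},
$$
(PH+HP)(\xi,\eta)=\int_\Lambda f(\xi-\zeta)f(\eta+\zeta)\,d\zeta=m(\xi+\eta)H(\xi,\eta).
$$
The first equality is the classical product formula for Toeplitz and Hankel operators \cite{BS}. By \eqref{fourier} and \eqref{mass},
\begin{equation}
\label{on-f}
(P+H)f=mf,\qquad Rf=\frac c2f,\qquad R^2=\frac c2R .
\end{equation}
Therefore,
\begin{align*}
BD+DB&=(P+H)R+R(P+H)-2R^2-(PH+HP)\\
&=[m(\xi)+m(\eta)-c]\,R(\xi,\eta)-m(\xi+\eta)H(\xi,\eta).
\end{align*}
Substituting $H=R-D$, we obtain
\begin{equation}
\label{sylvester}
m(\xi+\eta)D(\xi,\eta)-(BD+DB)(\xi,\eta)=[a(\xi+\eta)-a(\xi)-a(\eta)]\,R(\xi,\eta).
\end{equation}
The right-hand side is nonnegative by \eqref{A}.

{\em Step 2: a maximum principle for \eqref{sylvester}.} Put $h:=(Hf)/f>0$. By \eqref{on-f}, $Bf=(m-\frac c2-h)f$. Since $B$ is symmetric and pointwise nonnegative, the inequality
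$$
2v(\xi)v(\eta)\le\frac{f(\eta)}{f(\xi)}v(\xi)^2+\frac{f(\xi)}{f(\eta)}v(\eta)^2
$$
gives, for every measurable $v\ge0$,
\begin{equation}
\label{schur}
\int_+v\,Bv\,d\xi\le\int_+\Big(m-\frac c2-h\Big)v^2\,d\xi .
\end{equation}
Let $Z:=\max\{-D,0\}$. Then $0\le Z\le H$, so that by Lemma \ref{lemma-basic}
\begin{equation}
\label{finite}
\int_+\int_+m(\xi+\eta)Z(\xi,\eta)^2\,d\xi\,d\eta\le\int_\Lambda(1+|s|)m(s)f(s)^2\,ds<\infty .
\end{equation}
Since $-D\le Z$ and $B\ge0$, equation \eqref{sylvester} implies the pointwise bound $m(\xi+\eta)Z\le BZ+ZB$. We multiply it by $Z(\xi,\eta)$, integrate, and apply \eqref{schur} in each variable:
\begin{align*}
\int_+\int_+m(\xi+\eta)Z(\xi,\eta)^2
&\le\int_+\int_+[m(\xi)+m(\eta)-c-h(\xi)-h(\eta)]Z(\xi,\eta)^2\\
&\le\int_+\int_+[m(\xi+\eta)-h(\xi)-h(\eta)]Z(\xi,\eta)^2 .
\end{align*}
The last step uses \eqref{A} again. By \eqref{finite} and the positivity of $h$, we conclude that $Z=0$, that is, $D\ge0$.

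If $a(\xi)=a(1)|\xi|$, the right-hand side of \eqref{sylvester} vanishes and Step 2 applies to $Z:=D$. The integral on the left of \eqref{finite} is again finite, because $0\le D\le R$ and $m(\xi+\eta)\le m(\xi)+m(\eta)$. Hence $D=0$.
\end{proof}

\begin{corollary}
\label{cor-bounds}
Let $\psi$ be a principal wave. If $\Omega=\R$, then
\begin{equation}
\label{bounds-R}
\frac1{c\,\|1/m\|_{L^2}^2}\le f(0)\le c+a(1).
\end{equation}
If $\Omega=\T$, then
\begin{equation}
\label{bounds-T}
a(1)\le f(0)<\frac{c+a(n)}{n+1}\qquad\text{for every }n\ge1 .
\end{equation}
In particular, $c>c_*$.
\end{corollary}

\begin{proof}
On the line, \eqref{mass} gives $cf(0)=\int f^2\le c^2f(0)^2\|1/m\|_{L^2}^2$, and \eqref{key} gives
$$
m(1)f(1)\ge\int_0^1f(\zeta)f(1-\zeta)\,d\zeta\ge f(0)f(1).
$$
On the circle, \eqref{key} gives $m(n)f(n)>\sum_{j=0}^nf(j)f(n-j)\ge(n+1)f(0)f(n)$ and also
$$
m(1)f(1)=2\sum_{j\ge0}f(j)f(j+1)\le\frac{2f(1)}{f(0)}\sum_{j\ge0}f(j)^2=f(1)\,[c+f(0)] .
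$$
This proves \eqref{bounds-T}, and the case $n=1$ shows that $c>a(1)$.
\end{proof}

\subsection{Principal waves in the BO equation}
\label{sec-23}

The next lemma is contained in the classification of \cite{AT}. We include a proof because it follows at once from Lemma \ref{lemma-key}.

\begin{lemma}
\label{lemma-BO}
If $a(\xi)=a(1)|\xi|$ and $c>c_*$, there is exactly one principal wave.
\end{lemma}

\begin{proof}
By Lemmas \ref{lemma-basic} and \ref{lemma-key}, a principal wave must have the form $f(\xi)=f(0)e^{-\gamma|\xi|}$ with $\gamma>0$. For such a function,
$$
f*f=f(0)\,(|\xi|+\gamma^{-1})f\quad\text{on }\R,\qquad f*f=f(0)\,(|\xi|+\coth\gamma)f\quad\text{on }\Z .
$$
Thus \eqref{fourier} holds if and only if $f(0)=a(1)$ and $c/a(1)$ equals $\gamma^{-1}$ or $\coth\gamma$ respectively. This determines a unique $\gamma>0$ for every $c>c_*$.
\end{proof}

Here $\|\psi_c\|^2=a(1)c$, which gives the cases of equality in Remark \ref{remark-sharp}.

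\section{Proof of Theorem \ref{theorem-1}}
\label{sec-3}

The spectral statements are proved in Section \ref{sec-31} for an arbitrary principal wave. They are used in Section \ref{sec-32} to obtain existence and uniqueness, and in Section \ref{sec-33} to obtain \eqref{slope}.

\subsection{The linearized operator}
\label{sec-31}

\begin{lemma}
\label{lemma-poincare}
Let $\psi$ be a principal wave and let $v\in X$.
\begin{itemize}
\item[(i)] $\langle\cH_cv,v\rangle+\dfrac2{f(0)}\langle v,\psi\rangle^2\ge0$.
\item[(ii)] If $\langle v,\psi\rangle=0$ and $\langle\cH_cv,v\rangle\le0$, then $v\in{\rm span}\{\psi'\}$.
\item[(iii)] If $v\ne0$, then $\langle(\cL_c+2\psi)v,v\rangle>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\xi,\eta\in\Lambda$ define $y(\xi):=\xi f(\xi)$ and
$$
\Gamma(\xi,\eta):=f(\xi-\eta)-\frac{f(\xi)f(\eta)}{f(0)},\qquad W(\xi,\eta):=\Gamma(\xi,\eta)\,y(\xi)\,y(\eta).
$$
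The kernel $\Gamma$ vanishes if $\xi\eta=0$. By Lemma \ref{lemma-key}, it is positive if $\xi\eta>0$ and nonpositive if $\xi\eta<0$. Hence $W\ge0$ everywhere, and $W>0$ if $\xi\eta>0$. Since $y$ is odd and $2f*y=\xi\,(f*f)=my$, we have
\begin{equation}
\label{marginal}
\int_\Lambda W(\xi,\eta)\,d\eta=\frac12m(\xi)y(\xi)^2 .
\end{equation}
Put $g:=\hat v/y$ for $\xi\neq0$. Expanding the square and using \eqref{marginal}, which also shows that all integrals converge absolutely, we find for either choice of sign that
\begin{multline}
\label{squares}
\langle\cL_cv,v\rangle\mp2\left[\langle\psi v,v\rangle-\frac{\langle v,\psi\rangle^2}{f(0)}\right]\\
=c\,\bar v^2+\iint_{\xi\eta\ne0}W(\xi,\eta)\,|g(\xi)\mp g(\eta)|^2\,d\xi\,d\eta .
\end{multline}
Here $\bar v$ is the mean value defined before Theorem \ref{theorem-2}. The upper sign gives (i).

Under the hypotheses of (ii), the right-hand side of \eqref{squares} with the upper sign vanishes. Then $\bar v=0$, and $g$ equals a constant $z_1+iz_2$ almost everywhere on $\xi>0$. Since $v$ is real, $\hat v=z_1|\xi|f+iz_2\xi f$. The condition $\langle v,\psi\rangle=0$ forces $z_1=0$, so $v=z_2\psi'$.

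The lower sign shows that $\langle(\cL_c+2\psi)v,v\rangle\ge0$. In the case of equality, $\bar v=0$ and $g(\xi)=-g(\eta)$ for almost all $\xi,\eta>0$. This implies $g=0$ and $v=0$, which proves (iii).
\end{proof}

By \eqref{mass}, statement (i) is the inequality \eqref{main-ineq}. Next, consider the operator
$$
\cK v:=2\cL_c^{-1}(\psi v),\qquad\text{so that}\qquad\langle\cH_cv,v\rangle=((I-\cK)v,v)_X .
$$
On $L^2(\Omega)$ it is unitarily equivalent to the integral operator with kernel $2f(\xi-\eta)/m(\xi)$. On $X$ it is self-adjoint and unitarily equivalent to the integral operator with kernel $2f(\xi-\eta)/\sqrt{m(\xi)m(\eta)}$. Both kernels are square integrable because $f$ and $1/m$ belong to $L^2(\Lambda)$. Hence $\cK$ is compact on both spaces. Equation \eqref{ode} and its derivative give $\cK\psi=2\psi$ and $\cK\psi'=\psi'$.

\begin{corollary}
\label{cor-spectrum}
At every principal wave, $\cH_c$ has the spectral properties stated in Theorem \ref{theorem-1}. The restriction of $\cK$ to the orthogonal complement of $\{\psi,\psi'\}$ in $X$ has norm $r_0<1$.
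\end{corollary}

\begin{proof}
Since $\cK$ is compact, the essential spectrum of $\cH_c$ is contained in $[c,\infty)$. We have $\langle\cH_c\psi,\psi\rangle=-\|\psi\|_X^2<0$, and the quadratic form of $\cH_c$ is nonnegative on a hyperplane by Lemma \ref{lemma-poincare}(i). Hence there is exactly one negative eigenvalue, counted with multiplicity.

If $\cH_cv=0$, choose $\beta$ so that $w=v-\beta\psi$ satisfies $\langle w,\psi\rangle=0$. Then $\langle\cH_cw,w\rangle=-\beta^2\|\psi\|_X^2$. By Lemma \ref{lemma-poincare}(i) and (ii), $\beta=0$ and $v\in{\rm span}\{\psi'\}$.

It follows that $2$ and $1$ are the only eigenvalues of $\cK$ in $[1,\infty)$ and that both are simple. By Lemma \ref{lemma-poincare}(iii), there is no eigenvalue in $(-\infty,-1]$. Compactness gives $r_0<1$.
\end{proof}

\subsection{Existence and uniqueness}
\label{sec-32}

We deform $a$ into the BO symbol. The cone $\cC$ has empty interior, so the implicit function theorem alone does not keep the solution in $\cC$. For this purpose we use a version of Petviashvili's iteration.

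\begin{lemma}
\label{lemma-open}
Let $m_\tau=c_\tau+a_\tau$, where $c_\tau>0$, each $a_\tau$ satisfies \eqref{A}, and the map $\tau\mapsto1/m_\tau\in L^2(\Lambda)$ is continuous on an interval. Let $\psi$ be a principal wave for $\tau=\tau_0$. Then $\psi$ has a neighborhood in $L^2_{\rm even}(\Omega)$ that contains exactly one solution of $m_\tau\hat u=\hat u*\hat u$ for every $\tau$ close to $\tau_0$. This solution is a principal wave and tends to $\psi$ as $\tau\to\tau_0$.
\end{lemma}

\begin{proof}
Let $N_\tau(u)$ have the Fourier transform $(\hat u*\hat u)/m_\tau$. By \eqref{bilinear}, $N_\tau$ is a bounded quadratic map of $L^2_{\rm even}$ that depends continuously on $\tau$ in norm. The derivative of $u-N_{\tau_0}(u)$ at $\psi$ is $I-\cK$. Since $\cK$ is compact and maps $L^2$ into $X$, and since $\psi'$ is odd, Corollary \ref{cor-spectrum} shows that $I-\cK$ is invertible on $L^2_{\rm even}$. The implicit function theorem gives a locally unique solution $\psi^\tau$, which tends to $\psi$ and hence is non-constant. By Lemma \ref{lemma-basic}, it remains to show that $\psi^\tau\in\cC$.

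Define, for $w$ near $\psi$ in $L^2_{\rm even}$,
\begin{equation}
\label{ell}
\ell(w):=\frac{\langle w,\psi^2\rangle}{\langle\psi,\psi^2\rangle},\qquad\Phi_\tau(w):=\frac{N_\tau(w)}{\ell(w)^2}.
\end{equation}
Then $\Phi_{\tau_0}(\psi)=\psi$ and $\Phi_{\tau_0}'(\psi)v=\cK v-2\ell(v)\psi$. This derivative is compact and has its range in $X$, where $v\mapsto\ell(v)\psi$ is the orthogonal projection onto ${\rm span}\{\psi\}$. By Corollary \ref{cor-spectrum}, its spectral radius on $L^2_{\rm even}$ is at most $r_0<1$. Hence its norm is less than one in some equivalent norm of $L^2_{\rm even}$.

For $\tau$ close to $\tau_0$, the map $\Phi_\tau$ is therefore a contraction of a small closed ball centered at $\psi$, and its fixed point $w_\tau$ tends to $\psi$ as $\tau\to\tau_0$. The iterates $\Phi_\tau^n(\psi)$ converge to $w_\tau$ and belong to $\cC$ by \eqref{cone}, so $w_\tau\in\cC$. The function $w_\tau/\ell(w_\tau)^2$ is a fixed point of $N_\tau$ close to $\psi$, so it equals $\psi^\tau$.
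\end{proof}

\begin{lemma}
\label{lemma-unique}
For every $c>c_*$ there is exactly one principal wave $\psi_c$, and the map $c\mapsto\psi_c\in X$ is real analytic.
\end{lemma}

\begin{proof}
Fix $c>c_*$ and let
$$
a_\tau(\xi):=(1-\tau)a(\xi)+\tau a(1)|\xi|,\qquad m_\tau:=c+a_\tau,\qquad\tau\in[0,1].
$$
Each $a_\tau$ satisfies \eqref{A}, and $a_\tau(1)=a(1)$. Thus \eqref{growth} holds uniformly in $\tau$, and $1/m_\tau$ is continuous in $L^2(\Lambda)$ by dominated convergence.

Let $\Sigma\subset[0,1]\times L^2(\Omega)$ be the set of pairs $(\tau,\psi)$ such that $\psi$ is a principal wave for $m_\tau$. We claim that $\Sigma$ is compact. By \eqref{mass} and Corollary \ref{cor-bounds}, $0\le f(\xi)\le C/(1+|\xi|)$ on $\Sigma$. Helly's selection theorem and dominated convergence show that every sequence in $\Sigma$ has a convergent subsequence. The limit belongs to $\cC$ and solves the limiting equation. It is not zero, since $\|\psi\|^2=cf(0)$ is bounded below on $\Sigma$ by Corollary \ref{cor-bounds}. On the circle, the only nonzero constant solution is $c$, and it is excluded because $f(0)<(c+a(1))/2<c$ on $\Sigma$. By Lemma \ref{lemma-basic}, the limit is a principal wave, and the claim follows.

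By compactness and Lemma \ref{lemma-open}, the number of principal waves is finite and locally constant in $\tau$. It equals one at $\tau=1$ by Lemma \ref{lemma-BO}, and hence also at $\tau=0$.

The map $(c,u)\mapsto u-\cL_c^{-1}(u^2)$ is analytic on $(0,\infty)\times X_{\rm even}$, and its derivative $I-\cK$ in $u$ is invertible at $\psi_c$. The analytic branch through $\psi_c$ consists locally of principal waves, by Lemma \ref{lemma-open} with $c$ as the parameter. By uniqueness it coincides with $c\mapsto\psi_c$.
\end{proof}

\subsection{The slope condition}
\label{sec-33}

A dot will denote the derivative in $c$. Differentiating \eqref{ode} gives $\cH_c\dot\psi_c=-\psi_c$. Put
$$
q:=\langle\dot\psi_c,\psi_c\rangle,\qquad\beta:=q/\|\psi_c\|^2,\qquad w:=\dot\psi_c-\beta\psi_c .
$$
Then $\langle w,\psi_c\rangle=0$, and Lemma \ref{lemma-poincare}(i) gives
$$
0\le\langle\cH_cw,w\rangle=q-\beta^2\|\psi_c\|_X^2 .
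$$
Thus $q\ge0$. If $q=0$, then Lemma \ref{lemma-poincare}(ii) shows that $\dot\psi_c\in\ker\cH_c$, which is false. Hence $q>0$. Lemma \ref{lemma-poincare}(i) for $v=\dot\psi_c$ reads $-q+2q^2/f(0)\ge0$, so that
$$
\frac d{dc}\|\psi_c\|^2=2q\ge f(0)=\frac1c\|\psi_c\|^2 .
$$
Together with Corollaries \ref{cor-bounds} and \ref{cor-spectrum} and Lemmas \ref{lemma-poincare} and \ref{lemma-unique}, this proves Theorem \ref{theorem-1}.

\section{Proof of Theorem \ref{theorem-2}}
\label{sec-4}

\subsection{Orbital stability}

By Lemma \ref{lemma-basic}, $b\mapsto\psi_c(\cdot-b)$ is a smooth curve in $X$. On the line it tends weakly to zero as $|b|\to\infty$. Hence the infimum defining $d_c(u)$ is attained if $d_c(u)<\|\psi_c\|_X$. After a translation of $u$ we may then write
\begin{equation}
\label{decomposition}
u=\psi_c+v,\qquad(v,\psi_c')_X=0,\qquad\|v\|_X=d_c(u).
\end{equation}
Consider the conserved, translation invariant functional
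$$
V(u):=(E+cF)(u)-(E+cF)(\psi_c)+\frac2{f(0)}\,[F(u)-F(\psi_c)]^2 .
$$
It satisfies
$$
V(\psi_c+v)=\frac12Q(v)+O(\|v\|_X^3),\qquad Q(v):=\langle\cH_cv,v\rangle+\frac4{f(0)}\langle v,\psi_c\rangle^2 .
$$
By Lemma \ref{lemma-poincare}(i) and (ii), $Q$ is nonnegative and vanishes only on ${\rm span}\{\psi_c'\}$. Since $Q$ is the form of a compact perturbation of the identity in $X$, it is coercive on the orthogonal complement of $\psi_c'$. By \eqref{decomposition}, there are $\epsilon_0>0$ and $C\geq1$ such that
$$
C^{-1}d_c(u)^2\le V(u)\le C\,d_c(u)^2\qquad\text{if }d_c(u)\le\epsilon_0 .
$$
If $d_c(u(0))\le\epsilon_0/(2C)$, then conservation of $V$ and continuity of $t\mapsto d_c(u(t))$ give $d_c(u(t))\le C\,d_c(u(0))$ on $I$. This proves (a).

\subsection{Minimizers of the energy}

Part (b) follows from the next two lemmas.

\begin{lemma}
\label{lemma-momentum}
The function $c\mapsto F(\phi_c)$ has positive derivative on $(c_*,\infty)$.
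\end{lemma}

\begin{proof}
On the line this is \eqref{slope}. On the circle, \eqref{ode} and \eqref{mass} give
\begin{gather*}
(\omega_c+\cA)\phi_c=\phi_c^2-\|\phi_c\|^2,\\
\|\phi_c\|^2=f(0)[c-f(0)],\qquad c^2=\omega_c^2+4\|\phi_c\|^2 .
\end{gather*}
Since $\cH_c=\omega_c+\cA-2\phi_c$, differentiation of the first identity shows that $\cH_c\dot\phi_c+\dot\omega_c\phi_c$ is a constant function.

Suppose that $\langle\dot\phi_c,\phi_c\rangle=0$ for some $c$. As $\dot\phi_c$ has zero mean, we get $\langle\dot\phi_c,\psi_c\rangle=0$ and $\langle\cH_c\dot\phi_c,\dot\phi_c\rangle=0$. Since $\dot\phi_c$ is even, Lemma \ref{lemma-poincare}(ii) gives $\dot\phi_c=0$, and then $\dot\omega_c=0$. This contradicts the derivative of the third identity.

Hence the derivative of $F(\phi_c)$ never vanishes. It is positive because $F(\phi_c)>0$ and, by \eqref{bounds-T}, $f(0)\to a(1)$ and $F(\phi_c)\to0$ as $c\to a(1)$.
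\end{proof}

For $u\in X_0$, define $u^\sharp\in X_0$ as follows: its Fourier transform is even, and its restriction to the positive frequencies is the nonincreasing rearrangement of the restriction of $|\hat u|$. Then
\begin{equation}
\label{rearrangement}
\|u^\sharp\|=\|u\|,\qquad\langle\cA u^\sharp,u^\sharp\rangle\le\langle\cA u,u\rangle,\qquad\langle(u^\sharp)^2,u^\sharp\rangle\ge\langle u^2,u\rangle .
\end{equation}
The second relation follows by decomposing $|\hat u|^2$ into level sets. Since $a$ is strictly increasing, it is an equality only if $|\hat u|=\widehat{u^\sharp}$ almost everywhere.

The third relation follows from the inequality $(g*g*g)(0)\le(g^**g^**g^*)(0)$, where $g^*$ is the symmetric nonincreasing rearrangement of $g\ge0$. On $\R$ this is Riesz's inequality. On $\Z$ it is the Hardy--Littlewood inequality, valid for even sequences that take their largest value at $0$; see \cite[Chapter X]{HLP} for both. To apply it, we give $|\hat u|$ a large value $s$ at $0$, which adds $3s\|u\|^2+s^3$ to both sides.

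\begin{lemma}
\label{lemma-minimizer}
For every $\mu>0$, the infimum $e(\mu)$ of $E$ on $\{u\in X_0:F(u)=\mu\}$ is attained, and every minimizer is a translate of some $\phi_c$.
\end{lemma}

\begin{proof}
The embedding $H^{1/6}\subset L^3$ and interpolation give $|\langle u^2,u\rangle|\le C\|u\|^2\|u\|_{H^{1/2}}$. Hence $e(\mu)$ is finite and a minimizing sequence $\{u_j\}$ is bounded in $X$. On the circle, a minimizer exists because the embedding $X\subset L^3$ is compact.

On the line, take $\hat u=\sqrt{\mu n}\,\mathbf 1_{[-1/n,1/n]}$. Since $a(1/n)\le a(1)/n$, we have $E(u)\le\mu a(1)n^{-1}-\mu^{3/2}n^{-1/2}$, so $e(\mu)<0$. By \eqref{rearrangement} we may assume that $u_j=u_j^\sharp$. Monotonicity and the bound in $H^{1/2}$ give
$$
\hat u_j(\xi)\le C(|\xi|+\xi^2)^{-1/2}\in L^{3/2}(\R).
$$
By Helly's theorem and dominated convergence, a subsequence of $\hat u_j$ converges in $L^{3/2}$. Thus $u_j\to u$ in $L^3$ and weakly in $X$, so that $E(u)\le e(\mu)<0$ and $0<F(u)\le\mu$. Since $E(tu)<E(u)$ for $t>1$, we must have $F(u)=\mu$, and $u$ is a minimizer.

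Now let $u$ be any minimizer, on either domain. By \eqref{rearrangement}, $u^\sharp$ is also a minimizer, $|\hat u|=\widehat{u^\sharp}$, and the cubic terms of $u$ and $u^\sharp$ agree.

On the line, every minimizer $w$ solves $(\omega+\cA)w=w^2$ with some multiplier $\omega$, and
$$
\omega\|w\|^2=\langle w^2,w\rangle-\langle\cA w,w\rangle>0
$$
because $E(w)<0$. Hence $\hat u$ is continuous and $u^\sharp$ is a principal wave.

On the circle, $(\omega+\cA)u^\sharp=(u^\sharp)^2-2\mu$ for some $\omega\in\R$. Let $s$ be the positive root of $s(\omega+s)=2\mu$. Then $\psi=u^\sharp+s$ solves \eqref{ode} with $c=\omega+2s>0$. Moreover, $m(1)\hat\psi(1)\le\|\psi\|^2=c\hat\psi(0)$, so $\psi\in\cC$ and $\psi$ is a principal wave.

In both cases $u^\sharp=\phi_c$ for some $c$. Thus $\hat u=\chi f$ for $\xi\ne0$, with $f=\hat\psi_c>0$ and $|\chi|=1$. Equality of the cubic terms forces $\chi(\xi)\chi(\eta)=\chi(\xi+\eta)$ for $\xi,\eta>0$. Therefore $\chi(\xi)=e^{-ib\xi}$ for some $b\in\R$, and $u=\phi_c(\cdot-b)$.
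\end{proof}

\subsection{Minimizers of the quotient}

On the line, $\omega_c=c$. On the circle, \eqref{bounds-T} with $n=1$ shows that $\omega_c>-a(1)$ and that $\omega_c\to-a(1)$ as $c\to a(1)$, while $n=3$ gives $\omega_c>(c-a(3))/2$. Hence the range of $c\mapsto\omega_c$ is $(-c_*,\infty)$, and $\omega_c+\cA$ is positive on $X_0$.

We compare the two variational problems in the way familiar from nonlinear Schr\"odinger equations \cite{DST}. Let $S:=E+\omega_cF$. Given $u\in X_0$ with $\langle u^2,u\rangle>0$, choose $t_0>0$ with $F(t_0u)=F(\phi_c)$. By part (b),
$$
\frac16J(u)=\max_{t>0}S(tu)\ge S(t_0u)\ge S(\phi_c)=\frac16J(\phi_c).
$$
The last equality follows from
\begin{equation}
\label{nehari}
\langle(\omega_c+\cA)\phi_c,\phi_c\rangle=\langle\phi_c^2,\phi_c\rangle .
\end{equation}
Thus $\phi_c$ minimizes $J$. If $u$ is another minimizer, then $E(t_0u)=E(\phi_c)$, and $t_0u$ is a translate of $\phi_c$ by (b).

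Finally, if $\omega_{c'}=\omega_c$, then $\phi_{c'}$ is a positive multiple of a translate of $\phi_c$. The factor equals one by \eqref{nehari}, and Lemma \ref{lemma-momentum} gives $c'=c$. This proves (c).

\section{Proof of Theorem \ref{theorem-3}}
\label{sec-5}

Since $X\subset L^4$, the map $T_c$ is smooth near $\psi_c$ in $X$. It commutes with translations and fixes $\psi_c$. The quotient in \eqref{T} equals $1$ at $\psi_c$ and has the derivative $-\ell$ there, where $\ell$ is defined by \eqref{ell} with $\psi=\psi_c$. Therefore
$$
T_c'(\psi_c)v=\cK v-2\ell(v)\psi_c .
$$
This operator annihilates $\psi_c$ and agrees with $\cK$ on the orthogonal complement of $\psi_c$ in $X$. By Corollary \ref{cor-spectrum},
$$
\|T_c'(\psi_c)v\|_X\le r_0\|v\|_X\qquad\text{if }(v,\psi_c')_X=0 .
$$

Fix $r\in(r_0,1)$. If $d_c(w)\le\epsilon$, we write a translate of $w$ in the form \eqref{decomposition}. For small $\epsilon$ we obtain
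$$
\|T_c(\psi_c+v)-\psi_c\|_X\le r_0\|v\|_X+C\|v\|_X^2\le r\|v\|_X .
$$
Hence $d_c(T_c(w))\le r\,d_c(w)$ and $\|T_c(w)-w\|_X\le2d_c(w)$. By induction, all iterations are defined and
$$
d_c(w_n)\le r^nd_c(w_0),\qquad\|w_{n+1}-w_n\|_X\le2r^nd_c(w_0).
$$
The sequence $\{w_n\}$ converges in $X$ to a limit $w_\infty$ with $d_c(w_\infty)=0$, that is, to a translate of $\psi_c$. Summing the last bound gives the estimate of Theorem \ref{theorem-3} with $C=2/(1-r)$.

\end{document}
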